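# Convergence of the truncated functional renormalization group for fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The functional renormalization group is applied by cutting off the hierarchy of flow equations for the irreducible vertices at a finite number $M$ of legs. We prove that, for weakly coupled fermions, the truncated flows converge to the exact flow with an error $O(2^{-M})$. The admissible couplings depend neither on $M$ nor on the number of scales. The result covers the Gross–Neveu model, uniformly in the ultraviolet cutoff, and critical long-range symplectic fermions in $d\le3$, including their non-Gaussian fixed point and its critical exponent. The proof uses no trees and no determinant bounds. It rests on the fact that, in phase space coordinates, the Pauli principle makes the flow equation behave like an equation of first order.

## 1. Introduction

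Wilson's renormalization group describes a field theory by a family of effective actions, one for each scale. When the scale varies continuously, this family solves Polchinski's equation [1]. Its Legendre transform generates the one-particle irreducible (1PI) vertices and solves the equation of Wetterich and Morris [2–4]. This second equation is the basis of the functional renormalization group, a standard tool for correlated electrons and critical phenomena [5, 6].

The equation is an infinite hierarchy, since the vertex with $m$ legs is driven by the one with $m+2$ legs. The *vertex expansion* closes it by discarding all vertices with more than $M$ legs. One expects to recover the exact theory as $M\to\infty$ at fixed coupling, also in situations where bare perturbation theory is useless. The evidence for this and for related approximations comes from power counting [4], low loop orders [7] and numerical work [8]. We know of no proof for an interacting theory with infinitely many scales.

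Much more is known about the exact fermionic flow. Tree formulas and majorants for Polchinski's equation were developed in [9–12]. The Gross–Neveu model was constructed with discrete scales in [13, 14] and with continuous ones in [15, 16]. A non-Gaussian fixed point of long-range symplectic fermions was constructed in [17–19]. Obernolte and Salmhofer [20] recently solved Polchinski's equation by a convergent sum over binary trees, for a covariance that is linear in the flow parameter. They ask for a treatment of general scale dependence in which the two-point terms are absorbed continuously into the propagator, as proposed in [21]. The 1PI equation performs such an absorption.

These methods do not directly apply to a truncation. They combine Feynman graphs into determinants, and a truncation keeps some graphs of a given order and drops others. Without cancellations, closing a loop on a vertex with $m$ legs costs a factor $m^2$. The resulting estimates require a coupling that shrinks as $M$ grows.

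In this paper we prove that the vertex expansion converges. Theorem 1 treats a bounded interval of scales and general scale dependence. Theorem 2 treats renormalized flows through arbitrarily many scales. Theorem 3 treats the non-Gaussian fixed point. The existence of the exact theories is known in other schemes, by the works just cited. What is new is the control of the 1PI equation and of all its truncations.

We expand the field in modes that are localized in position and momentum. A monomial contains each mode at most once, and this reduces the cost of a loop to an amount that a time-dependent norm can absorb. In this norm the truncation is a projection of norm one, so a single contraction argument handles every $M$. Exploiting the Pauli principle through local expansions of the field is an old idea [13, 14, 22]. First-order majorants for fermionic flows go back to [10], and norms with a shrinking radius come from the Cauchy–Kowalevski theorem. The main additional difficulty is that the 1PI equation has field-dependent coefficients, which involve all scales that have already been integrated out.

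## 2. Setup and main results

### 2.1 Functionals and norms

Let $\psi_a(x)$, with $x\in\mathbb R^d$ and $a\in\{1,\dots,n\}$, be Grassmann fields. We write $|\cdot|$ for the maximum norm and $\langle p\rangle=1+|p|$, and we fix
$$
\alpha=\tfrac d2+\epsilon,\quad |\epsilon|\le\tfrac1{32},\qquad \theta=\tfrac{d-\alpha}2,\qquad \delta=\tfrac18,\qquad \beta=\alpha-\delta,\qquad q=d+2 .
$$
Propagators will decay like $|p|^{-\alpha}$, so $\theta$ is the dimension of the field. Constants called $c,c_0,c_1$ depend only on $d$ and $n$.

A *functional* is a formal sum
$$
\Gamma=\sum_{m=2,4,\dots}\int\Gamma_m(x_1,\dots,x_m)\,\psi(x_1)\cdots\psi(x_m)
$$
with antisymmetric, translation invariant kernels. Component indices are suppressed. The kernel $\Gamma_m$ is specified by its vertex function $\hat\Gamma_m$, a continuous function on the hyperplane $\sum p_i=0$.

Fix a real even $\varphi\in C_c^\infty((-1,1)^d)$ with $\sum_{k\in\mathbb Z^d}\varphi(p-k)^2=1$. For $\mathbf k\in(\mathbb Z^d)^m$, let $\Gamma_{m,\mathbf k}$ be the kernel with vertex function $\hat\Gamma_m\prod_i\varphi(p_i-k_i)$. It vanishes unless $|\sum k_i|\le m$. For a finite set of points put $\omega=(1+\operatorname{diam})^q$, and let
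$$
[\Gamma_m]_{\mathbf k}=\sum_{a_1,\dots,a_m}\int dx_2\cdots dx_m\;\omega(x_1,\dots,x_m)\,|\Gamma_{m,\mathbf k}(x_1,\dots,x_m)| .
$$
Let $\langle\mathbf k\rangle=\max_i\langle k_i\rangle$. Let $\Theta_j(\mathbf k)$ be the sum of the numbers $|k_i|^{1/2}$ with the $j$ largest omitted. We set
$$
|\Gamma_m|_{r,\tau}=\sup_{\mathbf k}\,e^{-r\Theta_2(\mathbf k)}\langle\mathbf k\rangle^{-\tau}[\Gamma_m]_{\mathbf k},
\qquad
\|\Gamma\|_{h,r}=\sum_m h^{m-2}|\Gamma_m|_{r,\delta}.
$$
Thus a vertex may grow only slowly when one large momentum passes through it. For a quadratic functional $\Sigma$ the parameter $r$ plays no role, and we write $|\Sigma|_\tau$. For $r\le7$, $\tau\in\{\delta,\alpha\}$ and all $|p_i|\le1$,
$$
|\hat\Gamma_m(p)|\le c^m|\Gamma_m|_{r,\tau}.\tag{1}
$$

### 2.2 The flow equation and its truncations

Consider first finitely many generators, with left derivatives $\partial_\mu$, and a Gaussian measure with antisymmetric covariance $C=C_t$. Let $e^{-\mathcal G}=\mu_C*e^{-V}$ and $J=\nabla\mathcal G$. The 1PI action is defined by
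$$
\Gamma(\psi-CJ)=\mathcal G(\psi)+\tfrac12(J,CJ).
$$
Polchinski's equation for $\mathcal G$ is equivalent to the case $M=\infty$ of
$$
\dot\Gamma=-\tfrac12\,P_M\operatorname{Tr}\big[\dot C\,H\,(1+CH)^{-1}\big],\qquad H_{\mu\nu}=\partial_\nu\partial_\mu\Gamma ,\tag{2}
$$
see [3, 4]. Here $P_M$ deletes the terms of degree greater than $M$, and $P_\infty=1$. If $C_0=0$, then $\Gamma(0)=V$.

We call (2), for $M\in\{4,6,\dots,\infty\}$, the *flow at level $M$*. Level 4 is the usual one-loop scheme with self-energy feedback.

On $\mathbb R^d$ we read (2) by expanding the inverse in a geometric series and dropping the constant term. Every term is then a one-loop integral. A solution is a family of functionals whose vertex functions satisfy the time-integrated equation at every momentum.

### 2.3 Convergence on a bounded interval of scales

Let $C_t(p)=-C_t(-p)^{\mathsf T}$ be continuously differentiable in $t\in[0,T]$. We assume that all $p$-derivatives of order at most $2d+3$ satisfy
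$$
|\partial C_t(p)|\le\kappa\langle p\rangle^{-\alpha},\qquad|\partial\dot C_t(p)|\le\kappa e^{-|p|}.\tag{3}
$$
The covariance $C_t$ itself need not have an ultraviolet cutoff or a finite Gram constant.

**Theorem 1.** *There is a constant $c_0$ with the following property. Assume (3) and $h^2\ge c_0\kappa T$. Let $\Sigma$ be quadratic and let $U$ be a functional, with*
$$
c_0\kappa\,\big(|\Sigma|_\alpha+\|U\|_{h,1}\big)<1 .
$$
*Then for every $M$ the flow at level $M$ with initial value $\Sigma+P_MU$ has a solution $\Sigma+U^M(t)$ on $[0,T]$. It is holomorphic in $(\Sigma,U)$, and*
$$
\|U^M(t)\|_{h/c_0,7}\le c_0\|U\|_{h,1},\qquad
\|U^M(t)-U^\infty(t)\|_{h/c_0,7}\le c_0\,2^{-M}\|U\|_{h,1}.\tag{4}
$$

### 2.4 Convergence on all scales

Fix a smooth radial function $u_0\ge0$, not identically zero, whose derivatives of every order are $O(e^{-|p|})$. We use the scale decomposition
$$
\dot C_t(p)=e^{\alpha t}u(e^tp)
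$$
in two models.

**Model S** (symplectic fermions). Here $d\in\{1,2,3\}$, and $n=N\ge4$ is even with $N\ne8$. With $\Omega$ the standard symplectic matrix,
$$
u=\Omega u_0,\qquad \psi^2=\textstyle\sum\Omega_{ab}\psi_a\psi_b,\qquad\mathcal V=\int(\psi^2)^2 .
$$
The full propagator is proportional to $\Omega|p|^{-\alpha}$. All functionals are $Sp(N)$ invariant.

**Model GN** (Gross–Neveu). Here $d=2$ and $\epsilon=0$. The fields $\psi_+$ and $\psi_-$ have $N\ge3$ components each. The matrix $u$ is diagonal, with entries $i(p_1\pm ip_2)u_0$ on $\psi_\pm$, and $\mathcal V=\int(\psi_+\cdot\psi_-)^2$. All functionals are invariant under $O(N)$ and under $\psi_+\to-\psi_+$.

**Theorem 2.** *Fix a model and $u_0$, and let $C_t=\int_0^t\dot C_s\,ds$. There are constants $L,K,g_{\max}>0$ such that the following holds for all $\bar g\le g_{\max}$ and all $M$.*

*(i) In model S, let $0\le\epsilon\le\bar g$ and $0<\operatorname{sgn}(8-N)\,g\le\bar g$. There is a mass $\mathsf m_M$ such that the flow at level $M$ with initial value $\mathsf m_M\int\psi^2+g\mathcal V$ has a solution $\Gamma^M(t)$ for all $t\ge0$.*

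*(ii) In model GN, let $0<g\le\bar g$, and let $j_{\max}\in\mathbb N$ be arbitrary. There is a bare coupling $g_M$ such that the flow at level $M$ with initial value $g_M\mathcal V$ has a solution $\Gamma^M(t)$ on $[0,j_{\max}\log L]$ whose quartic coupling, at zero momentum and at the final time, equals $g$.*

*In both cases, for all these $t$, all $m$, and all $|p_i|\le\Lambda=e^{-t}$,*
$$
|\hat\Gamma^M_m(t;p)|\le\bar g\,K^m\Lambda^{d-m\theta},\qquad
|\hat\Gamma^M_m(t;p)-\hat\Gamma^\infty_m(t;p)|\le2^{-M}\bar g\,K^m\Lambda^{d-m\theta}.\tag{5}
$$

In (ii), the ratio of the ultraviolet cutoff to the final scale is $L^{j_{\max}}$, and no constant depends on it.

To discuss fixed points, take $C_t=\int_{-\infty}^t\dot C_s\,ds$. Define the rescaling $S_\ell$ by
$$
\hat\Gamma_m(p)\mapsto\ell^{d-m\theta}\hat\Gamma_m(p/\ell).
$$
Let $\mathcal R^M_\ell$ be the flow at level $M$ from time $0$ to time $\log\ell$, followed by $S_\ell$. Put $\|\Gamma\|_*=|\Gamma_2|_\alpha+\|\Gamma-\Gamma_2\|_{h,1}$.

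**Theorem 3.** *In model S there are $L,h,\varrho,K,\epsilon_0>0$ such that the following holds for $0<|\epsilon|\le\epsilon_0$ and all $M$.*

*(i) The map $\mathcal R_L^M$ has exactly one nonzero fixed point $\Gamma_*^M$ with $\|\Gamma_*^M\|_*<\varrho$. It is stationary for the continuous flow, in the sense that $t\mapsto S_{e^{-t}}\Gamma_*^M$ solves (2).*

*(ii) The derivative of $\mathcal R^M_L$ at $\Gamma_*^M$ has exactly one spectral point of modulus greater than 2. It is a simple eigenvalue $L^{y_M}$, and*
$$
y_M=\alpha-2\epsilon\,\frac{N-2}{N-8}+O(\epsilon^2).
$$

*(iii) The fixed points and the exponents converge:*
$$
\|\Gamma_*^M-\Gamma_*^\infty\|_*+|y_M-y_\infty|\le K|\epsilon|\,2^{-M}.
$$

The number $1/y_M$ is the correlation length exponent at level $M$. Its first-order term agrees with the anomalous dimension found in [18].

## 3. Combinatorics of occupied modes

### 3.1 Phase space coordinates

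A *mode* is a triple $\mu=(x_\mu,k_\mu,a_\mu)\in\pi\mathbb Z^d\times\mathbb Z^d\times\{1,\dots,n\}$. Let $e_\mu$ be the function with values in component $a_\mu$ and with Fourier transform $\pi^{d/2}\varphi(p-k_\mu)e^{-ipx_\mu}$. Expanding in Fourier series on each cube $k+(-1,1)^d$ gives
$$
\sum_\mu e_\mu\otimes\bar e_\mu=1 .\tag{6}
$$
This is the standard tight frame of [23].

We substitute $\psi=\sum_\mu\xi_\mu e_\mu$, with independent Grassmann generators $\xi_\mu$. A functional $U$ is then described by its gradient
$$
X_\nu=\partial_\nu U=\sum_AX_{\nu,A}\,\xi^A .
$$
Here $A$ runs over finite *sets* of modes with $|A|$ odd, and $\xi^A$ is the ordered monomial. By translation invariance, $X_{\nu,A}=0$ unless
$$
\Big|k_\nu+\sum_{\mu\in A}k_\mu\Big|\le|A|+1 .\tag{7}
$$
We call such pairs $(\nu,A)$ *admissible*. We apply $\omega$ to the positions, and $\Theta_j$ to the wave numbers, of a collection of modes.

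For $\eta>0$ and $t\in[0,T]$ define
$$
w_t(\mu)=\eta\,e^{-3t/T}e^{-(6+t/T)|k_\mu|^{1/2}},\qquad w_t(A)=\prod_{\mu\in A}w_t(\mu),\qquad W_t(\nu,A)=\frac{w_t(A)}{w_t(\nu)} .
$$
For gradients with coefficients continuous in $t$, set
$$
\|X\|_\eta=\sup_\nu\,\langle k_\nu\rangle^{-\delta}\sum_A|A|^2\,\omega(\nu,A)\,\sup_t\,W_t(\nu,A)\,|X_{\nu,A}(t)| .
$$
The supremum over time stands inside the sum, as in the norms of Chemin and Lerner [24].

**Lemma 4** (Comparison of norms). *There is a constant $c_1$ such that:*

*(a) if $U$ does not depend on $t$, then $\|X\|_\eta\le c_1\|U\|_{c_1\eta,1}$;*

*(b) in general, $\|U(t)\|_{\eta/c_1,7}\le c_1\|X\|_\eta$.*

The proof is in Appendix A. By (b), the gradients of functionals with $\|X\|_\eta<\infty$ form a Banach space $\mathcal X_\eta$.

### 3.2 Damping and the Pauli principle

Put $\mathfrak d(A)=|A|+\Theta_1(A)$ and $B(\nu,A)=\sum_{\mu\in A}|k_\mu|^{1/2}-|k_\nu|^{1/2}$.

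**Lemma 5** (Damping). *For admissible pairs and $s\le t$,*
$$
B(\nu,A)\ge\tfrac12\Theta_1(A)-2|A|,\qquad W_t(\nu,A)\le e^3\,e^{-\mathfrak d(A)(t-s)/2T}\,W_s(\nu,A).
$$

*Proof.* For $a\ge b\ge0$ we have $\sqrt{a+b}\le\sqrt a+\frac12\sqrt b$. Start with the largest wave number in $A$ and add the others one at a time. With (7) this gives
$$
|k_\nu|^{1/2}\le\max_{\mu\in A}|k_\mu|^{1/2}+\tfrac12\Theta_1(A)+(|A|+1)^{1/2},
$$
which implies the first claim. The second follows from
$$
-T\partial_t\log W_t=3(|A|-1)+B\ge\tfrac12\mathfrak d(A)-3 .\qquad\square
$$

The next lemma is the only place where the Fermi statistics is essential.

**Lemma 6** (Pauli bound). *For every finite set $A$ of modes,*
$$
\Pi(A):=\sum_{\mu,\mu'\in A}\langle k_\mu\rangle^{-\beta}\langle k_{\mu'}\rangle^{-\beta}\langle x_\mu-x_{\mu'}\rangle^{-q}\le c\,\big(|A|+\Theta_3(A)\big).
$$

*Proof.* Remove from $A$ three modes with the largest wave numbers, and call the rest $A^\circ$. Pairs containing a removed mode contribute at most $6|A|$.

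Let $n_x$ be the sum of $\langle k_\mu\rangle^{-\beta}$ over the modes $\mu\in A^\circ$ with $x_\mu=x$. Since $q>d$, the remaining pairs contribute at most $c\sum_xn_x^2$. At a given position, each wave number occurs at most $n$ times. The Cauchy–Schwarz inequality therefore gives
$$
n_x^2\le n\sum_{k\in\mathbb Z^d}\langle k\rangle^{-2\beta-1/2}\sum_{\mu\in A^\circ:\,x_\mu=x}\langle k_\mu\rangle^{1/2}.
$$
The first sum converges, because $2\beta+\frac12\ge d+\frac3{16}$. Now sum over $x$. $\square$

### 3.3 The Laplacian with field-dependent coefficients

Consider matrices $D_{\mu\mu'}(t)=\sum_ED_{\mu\mu',E}(t)\,\xi^E$ with even entries. We use two norms:
$$
\|D\|_{\rm row}=\sup_\mu\sum_{\mu',E}(1+|E|)\,\omega(\mu,\mu',E)\,\frac{\langle k_\mu\rangle^\beta}{\langle k_{\mu'}\rangle^\beta}\,\sup_t\frac{w_t(\mu')w_t(E)}{w_t(\mu)}\,|D_{\mu\mu',E}(t)|,
$$
$$
\|D\|_{\rm cov}=\sup_{\mu,\mu'}\,\langle k_\mu\rangle^\beta\langle k_{\mu'}\rangle^\beta\sum_E(1+|E|)\,\omega(\mu,\mu',E)\,\sup_t\frac{w_t(E)}{w_t(\mu)w_t(\mu')}\,|D_{\mu\mu',E}(t)| .
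$$
The weight $\omega$ is submultiplicative for sets that share a point. Hence the first norm is a Banach algebra norm with $\|1\|_{\rm row}=1$, and
$$
\|RDR^{\mathsf T}\|_{\rm cov}\le\|R\|_{\rm row}^2\|D\|_{\rm cov}.\tag{8}
$$
Let $\mathcal B(D,X)$ be the restriction to admissible pairs of the array
$$
\frac12\int_0^tds\sum_{\mu,\mu'}D_{\mu\mu'}(s)\,\partial_{\mu'}\partial_\mu X_\nu(s).
$$

**Lemma 7.** $\ \|\mathcal B(D,X)\|_\eta\le c\,T\,\|D\|_{\rm cov}\|X\|_\eta$.

*Proof.* A nonzero term is labelled by a set $A$, two distinct modes $\mu,\mu'\in A$, and a set $E$ disjoint from $A\setminus\{\mu,\mu'\}$. It contributes to the coefficient with index $A'=(A\setminus\{\mu,\mu'\})\cup E$.

The weights factorize:
$$
W_s(\nu,A')=W_s(\nu,A)\,\frac{w_s(E)}{w_s(\mu)w_s(\mu')} .
$$
By Lemma 5, passing from $W_t(\nu,A')$ to $W_s(\nu,A')$ and integrating over $s$ yields a factor of at most $2e^3T/\mathfrak d(A')$.

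Let $\omega_1=\omega(\nu,A)$ and $\omega_2=\omega(\mu,\mu',E)$. Both are at least $\langle x_\mu-x_{\mu'}\rangle^q$. Therefore
$$
\omega(\nu,A')\le2^q\max(\omega_1,\omega_2)\le2^q\,\omega_1\omega_2\,\langle x_\mu-x_{\mu'}\rangle^{-q}.
$$
We now sum over $E$ using $\|D\|_{\rm cov}$, and then over $\mu,\mu'$. The lemma follows once we know that
$$
\Pi(A)\,\sup_{\mu,\mu',E}\frac{|A'|^2}{(1+|E|)\,\mathfrak d(A')}\le c\,|A|^2 .
$$
If $|E|>|A|$, then $|A'|\le2|E|$, so the quotient is at most 2. In this case we use $\Pi(A)\le|A|^2$.

If $|E|\le|A|$, then $|A|/3\le|A'|\le2|A|$, because $|A|\ge3$. Moreover $\Theta_1(A')\ge\Theta_1(A\setminus\{\mu,\mu'\})\ge\Theta_3(A)$. The quotient is thus at most $12|A|^2/(|A|+\Theta_3(A))$, and Lemma 6 applies. $\square$

## 4. Proof of convergence

### 4.1 Proof of Theorem 1

**The equation for the gradient.** Write $C_{\mu\nu}$ for the pairing of the kernel of $C$ with $\bar e_\mu\otimes\bar e_\nu$, and likewise for $\dot C$. Let
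$$
R=(1+CH)^{-1},\qquad D=R\,\dot C\,R^{\mathsf T}.
$$
The matrices $C$ and $H$ are antisymmetric and have even entries, so $R^{\mathsf T}=(1+HC)^{-1}$. It follows that $\partial_\nu(HR)=R^{\mathsf T}(\partial_\nu H)R$. Hence the gradient of the right side of (2), before truncation, is
$$
\tfrac12\sum_{\mu,\mu'}D_{\mu\mu'}\,\partial_{\mu'}\partial_\mu\,\partial_\nu\Gamma .\tag{9}
$$
Put $\Gamma=\Sigma+U(t)$ and let $X$ be the gradient of $U(t)$. The linear function $\partial_\nu\Sigma$ is annihilated by the second derivatives in (9). So we must solve
$$
X=P_M\big(X^0+\mathcal N(X)\big),\qquad\mathcal N(X)=\mathcal B(D,X),\tag{10}
$$
where $X^0$ is the gradient of the initial value $U$, and $D$ depends on $\Sigma$ and $X$.

**Bounds on the coefficients.** The entries $C_{\mu\nu}$ and $\dot C_{\mu\nu}$ vanish unless $|k_\mu+k_\nu|\le2$. Integration by parts and (3) give, uniformly in $t$,
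$$
|C_{\mu\nu}|\le c\kappa\,\langle k_\mu\rangle^{-\alpha}\langle x_\mu-x_\nu\rangle^{-2d-3},\qquad
|\dot C_{\mu\nu}|\le c\kappa\,e^{-|k_\mu|}\langle x_\mu-x_\nu\rangle^{-2d-3}.
$$
The second bound implies $\|\dot C\|_{\rm cov}\le c\kappa\eta^{-2}$.

Split $H=H^\Sigma+H^X$, with $H^X_{\nu\lambda}=\partial_\lambda X_\nu$. A monomial $\xi^A$ contributes to $|A|$ entries of a row of $H^X$, each with $1+|E|=|A|$. This is paid for by the factor $|A|^2$ in $\|X\|_\eta$. Since $\beta-\alpha+\delta=0$ and $\beta>0$, we obtain
$$
\|CH^X\|_{\rm row}\le c\kappa\|X\|_\eta .
$$
The matrix $H^\Sigma_{\nu\lambda}$ vanishes unless $|k_\nu+k_\lambda|\le2$. By (A1) below, its rows, weighted with $\omega$, have sums at most $c|\Sigma|_\alpha\langle k_\nu\rangle^\alpha$. Hence $\|CH^\Sigma\|_{\rm row}\le c\kappa|\Sigma|_\alpha$.

Let $\varrho_0=1/(c\kappa)$ with $c$ large. For $|\Sigma|_\alpha,\|X\|_\eta<2\varrho_0$, the geometric series for $R$ converges and $\|R\|_{\rm row}\le2$. By (8) and Lemma 7, $\mathcal N$ is holomorphic there, and
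$$
\|\mathcal N(X)\|_\eta\le c\kappa T\eta^{-2}\|X\|_\eta\le\tfrac18\|X\|_\eta
$$
provided $\eta^2\ge8c\kappa T$. By Cauchy's estimate, $\mathcal N$ has Lipschitz constant at most $\frac14$ on the ball of radius $\varrho_0$.

**The map $\mathcal N$ preserves $\mathcal X_\eta$.** Fix the number of vertices in the loop in (2) and the number of external legs. This leaves finitely many one-loop integrals. For bounded external momenta, each vertex has at most two large momenta, so it grows at most polynomially in the loop momentum. By (3), the integrals converge absolutely and define a functional.

Insert (6) on each line. The sums over wave numbers converge because of the decay of $\dot C$, and the sums over positions converge by the bounds above. Hence the time integral of the gradient of this functional is the corresponding term in the expansion of $\mathcal N(X)$. In particular, the restriction to admissible pairs discards nothing. The expansion converges in norm and $\mathcal X_\eta$ is complete, so $\mathcal N(X)\in\mathcal X_\eta$. The same argument shows that a solution of (10) solves (2).

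**Existence and convergence.** Take $\eta=h/c_1$. For $c_0$ large, all the above holds with both $\eta$ and $\eta/2$, and Lemma 4(a) gives $\|X^0\|_\eta\le\varrho_0/2$. The projection $P_M$ has norm one. So (10) has a unique solution $X^M$ in the ball of radius $\varrho_0$. It is holomorphic in the data, and $\|X^M\|_\eta\le2\|X^0\|_\eta$.

Subtracting the equations at levels $M$ and $\infty$ gives
$$
X^M-X^\infty=P_M\big(\mathcal N(X^M)-\mathcal N(X^\infty)\big)-(1-P_M)X^\infty .
$$
Terms of degree $m$ carry the weight $\eta^{m-2}$. Therefore
$$
\tfrac34\|X^M-X^\infty\|_{\eta/2}\le\|(1-P_M)X^\infty\|_{\eta/2}\le2^{-M}\|X^\infty\|_\eta .
$$
Lemma 4 converts these bounds into (4). $\square$

**Remark 8.** Suppose the initial value is a polynomial of degree $m_0$. The iteration of (10) shows that the term of order $j$ in the initial value has degree at most $j(m_0-2)+2$. Equation (2) determines such terms uniquely, by induction on $j$ and descending induction on the degree. Polynomials are dense. So our solutions preserve the symmetries of the models, and for small data two consecutive flows compose to the flow over the combined interval. For $M=\infty$ and $C_0=0$, the Taylor series is the sum of all 1PI graphs, which obeys the same recursion.

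### 4.2 Rescaling

**Lemma 9.** *Let $\ell\ge49$.*

*(a) $|S_\ell\Gamma_m|_{1,\delta}\le c^m\ell^{d-m\theta}|\Gamma_m|_{7,\delta}$.*

*(b) If $\hat\Gamma_4(0)=0$, then $|S_\ell\Gamma_4|_{1,\delta}\le c\,\ell^{2\epsilon-\delta}|\Gamma_4|_{7,\delta}$.*

*(c) Let $\sigma$ be quadratic, let $\hat\sigma$ vanish to order $v\in\{0,1,2\}$ at zero, and let $\tau\in\{\delta,\alpha\}$. With $y=\langle\mathbf k\rangle/\ell$,*
$$
[S_\ell\sigma]_{\mathbf k}\le c\,\langle\mathbf k\rangle^\alpha|\sigma|_\tau\times\begin{cases}y^{v-\alpha},&y\le1,\\ y^{\tau-\alpha},&y\ge1.\end{cases}
$$

The proof is in Appendix B.

In both models, the only invariant local quartic term is $\mathcal V$, by the first fundamental theorem of invariant theory for $Sp(N)$ and $O(N)$. The quadratic terms differ.

In model S, antisymmetry forces $\hat\sigma(p)$ to be $\Omega$ times an even function. Write $\sigma=\mathsf m(\sigma)\int\psi^2+\sigma^\circ$, where $\hat\sigma^\circ$ vanishes to second order at zero. Since $\delta<\alpha<2$, summing (c) over $\ell=L^i$ gives
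$$
\Big|\sum_{i\ge1}S_L^i\sigma_i^\circ\Big|_\alpha\le c\,\sup_i|\sigma_i|_\delta ,\qquad|S_L^i\sigma^\circ|_\alpha\le c\,|\sigma^\circ|_\alpha .\tag{11}
$$
The sum converges absolutely for each $\mathbf k$.

In model GN, $\hat\sigma$ is diagonal and odd, and $\alpha=1$. So (c) with $v=1$ gives
$$
|S_L^i\sigma|_\alpha\le c\,|\sigma|_\delta\qquad(i\ge1).\tag{12}
$$

### 4.3 One step of the flow

Equation (2) is covariant under rescaling. After rescaling by $S_{L^j}$, the flow on $[j\log L,(j+1)\log L]$ becomes the flow on $[0,\log L]$ with covariance
$$
C^{(j)}_t=\int_{-j\log L}^t\dot C_s\,ds .
$$
The case $j=\infty$ is that of Theorem 3. These covariances satisfy (3) on $[0,3\log L]$, with $\kappa$ independent of $j$ and $\epsilon$. We first choose $L$, in the proof of Lemma 10, and then $h$ according to Theorem 1. From now on $\|\cdot\|=\|\cdot\|_{h,1}$, and $K$ denotes constants that may depend on the model, $u_0$, $L$ and $h$.

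Write the initial value of a step as $\Sigma+U$, with
$$
U=g\mathcal V+Y+Z,\qquad\rho=|g|+\|Y\|+\|Z\| .
$$
Here $Y$ is quartic with $\hat Y(0)=0$, and $Z$ contains the degrees $m\ge6$.

To compare levels, we introduce a complex parameter $z$ and set
$$
U^z(t)=U^\infty(t)+z\,\big(U^M(t)-U^\infty(t)\big),\qquad|z|<2^M .
$$
For $M=\infty$ we take only $z=0$. By (4),
$$
\|U^z(t)\|_{h/c_0,7}\le2c_0\|U\|.\tag{13}
$$
Let $\sigma$ be the quadratic part of $U^z(\log L)$. Define the step by
$$
\Sigma'=S_L(\Sigma+\sigma),\qquad g'\mathcal V+Y'+Z'=S_L\big(U^z(\log L)-\sigma\big).
$$
This is the exact step for $z=0$, and the step at level $M$ for $z=1$.

**Lemma 10.** *For suitable $L$ and $h$, and for $\rho$ and $|\Sigma|_\alpha$ small, the step is holomorphic in $(z,\Sigma,U)$. Uniformly in $j,M,z,\epsilon$,*
$$
\begin{aligned}
|L^{-2\epsilon}g'-g+b_jg^2|&\le K\big(\|Z\|+\rho\|Y\|+\rho^3+\rho^2|\Sigma|_\alpha\big),\\
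\|Y'\|&\le\tfrac14\|Y\|+K\big(\|Z\|+\rho^2\big),\\
\|Z'\|&\le\tfrac14\|Z\|+K\rho^3,\\
|\sigma|_\delta&\le K\rho .
\end{aligned}
$$
*In model GN, moreover, $|\sigma|_\delta\le K(\|Y\|+\|Z\|+\rho^2)$. The numbers $b_j$ satisfy $K^{-1}\le|b_j|\le K$. They have the sign of $8-N$ in model S and are negative in model GN.*

*Proof.* We have $2\epsilon-\delta\le-\frac1{16}$ and $d-6\theta\le-\frac{13}{32}$. The constants in (13) and in Lemma 9 do not depend on $L$ or $h$. So for $L\ge49$ large enough,
$$
\|S_LY\|\le\tfrac14\|Y\|,\qquad\|Z'\|\le\tfrac18\|U\| .
$$
The second bound holds on a fixed ball. By Cauchy's estimate, $Z'$ is Lipschitz in $Z$ with constant $\frac14$ on the ball of half the radius.

All outputs are holomorphic and uniformly bounded. Setting $Z=0$ therefore changes each of them by $O(\|Z\|)$, and it remains to identify the lowest Taylor coefficients at $Z=0$.

A loop through vertices of degrees $m_i$ has $\sum(m_i-2)$ external legs. Consequently:

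- No vertex of degree $m\ge6$ appears before third order in $g\mathcal V+Y$.
- At first order, the quartic vertex does not change.
- At second order, it changes by the loop with two quartic vertices and with propagators dressed by $\Sigma$. This term is the same at all levels $M\ge4$.

For $\Sigma=Y=0$, the value of this loop at zero momentum is $-b_jg^2\mathcal V$, with $b_j$ computed in Appendix C. Taylor's theorem now gives the four bounds.

In model GN, the term of $\sigma$ that is linear in $g$ is an integral of the dressed single-scale propagator. That propagator is odd in $p$, so the term vanishes. $\square$

### 4.4 Proof of Theorem 2

We construct the whole sequence $(g_j,Y_j,Z_j,\Sigma_j)$ at once. We use the Earle–Hamilton theorem [25]: a holomorphic map from the open unit ball of a complex Banach space into the ball of radius $\frac12$ has a unique fixed point, to which its iterates converge. If the map depends holomorphically on a parameter, then so does the fixed point.

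**The reference sequence.** Define $\tilde g_j$ by
$$
1/\tilde g_{j+1}=L^{-2\epsilon}\big(1/\tilde g_j+b_j\big).\tag{14}
$$
In case (i) we solve forward from $\tilde g_0=g$. In case (ii) we solve backward from $\tilde g_{j_{\max}}=g$. In both cases $1/\tilde g_j$ is a sum of terms of one sign: a multiple of $1/g$, and multiples of the $b_i$.

It follows that $|\tilde g_j|\le K\bar g$ and $\tilde g_{j+1}/\tilde g_j=1+O(\bar g)$. In case (ii), also $\sum_j\tilde g_j^2\le K\bar g$.

**The domain.** Consider complex sequences for which the supremum over $j$ of
$$
2\,\Big|\frac{\tilde g_j}{g_j}-1\Big|,\qquad\frac{\|Y_j\|}{a\,\tilde g_j^2},\qquad\frac{\|Z_j\|}{a\,|\tilde g_j|^3},\qquad\frac{|\Sigma_j|_\alpha}{s}\tag{15}
$$
is less than one. In the variables $(1/g_j-1/\tilde g_j,Y_j,Z_j,\Sigma_j)$, this is the unit ball of a Banach space. We choose $a$ large, then $s$ small, then $g_{\max}$ small.

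On this domain $\rho_j\le3|\tilde g_j|$. Apply the step to the $j$-th element. By Lemma 10,
$$
1/g_j'=L^{-2\epsilon}\big(1/g_j+b_j+f_j\big),\qquad|f_j|\le K(a\bar g+s)\le\tfrac14|b_j| ,\tag{16}
$$
where the equation defines $f_j$.

**The map.** We associate a new sequence to the given one as follows.

1. The new couplings solve (14) with $b_j+f_j$ in place of $b_j$, with the same boundary value. All terms in the solution of (14) have one sign. So the new couplings satisfy $|\tilde g_j/g_j-1|\le\frac14$.

2. The new $Y_0$ and $Z_0$ vanish, and the new $Y_{j+1},Z_{j+1}$ are $Y_j',Z_j'$. By Lemma 10,
$$
\|Y_j'\|\le\big(\tfrac a4+K+Ka\bar g\big)\tilde g_j^2\le\tfrac a2\,\tilde g_{j+1}^2,\qquad
\|Z_j'\|\le\big(\tfrac a4+K\big)|\tilde g_j|^3\le\tfrac a2\,|\tilde g_{j+1}|^3 .
$$

3. The new quadratic terms are
$$
\begin{aligned}
\text{S:}\quad&\Sigma_j=\sum_{i<j}S_L^{j-i}\sigma_i^\circ-\sum_{i\ge j}L^{-\alpha(i-j)}\,\mathsf m(\sigma_i)\int\psi^2,\\
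\text{GN:}\quad&\Sigma_j=\sum_{i<j}S_L^{j-i}\sigma_i .
\end{aligned}\tag{17}
$$
They solve $\Sigma_{j+1}=S_L(\Sigma_j+\sigma_j)$. In model S, (11) gives $|\Sigma_j|_\alpha\le K\bar g$. In model GN, (12) gives $|\Sigma_j|_\alpha\le Ka\sum_i\tilde g_i^2\le Ka\bar g$. Both bounds are at most $s/2$.

This map is holomorphic and takes the unit ball into the ball of radius $\frac12$. Its fixed point is a trajectory of the steps, and it is holomorphic in $z$ for $|z|<2^M$.

For $z=0$ and $z=1$, we undo the rescalings and join the solutions from Theorem 1. This gives solutions of (2) at levels $\infty$ and $M$, with initial values of the required form. The bare parameters are real. Indeed, complex conjugation of the kernels, combined in model GN with the exchange $\psi_+\leftrightarrow\psi_-$, commutes with the map.

**The error.** Fix $j$ and a time $t$ within the step. By (1) and (13), the vertex functions of $\Sigma_j+U_j^z(t)$ at momenta $|p_i|\le1$ are bounded by $\bar gK^m$. They are holomorphic in the disc $|z|<2^M$. By the Schwarz lemma, their values at $z=1$ and $z=0$ differ by at most $2\cdot2^{-M}\bar gK^m$. Undoing the rescaling gives (5). $\square$

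### 4.5 Proof of Theorem 3

**Existence and convergence.** Apply the construction of Section 4.4 to constant sequences, with $j=\infty$ and $b=b_\infty$. The reference value is $\tilde g=(L^{2\epsilon}-1)/b$. The new coupling and the new quadratic term are
$$
\frac1g=\frac{b+f}{L^{2\epsilon}-1},\qquad
\Sigma=\sum_{i\ge1}S_L^i\sigma^\circ-\frac{\mathsf m(\sigma)}{1-L^{-\alpha}}\int\psi^2 ,\tag{18}
$$
and the new $Y,Z$ are $Y',Z'$. The estimates are unchanged, for either sign of $\epsilon$.

We obtain a fixed point $\Gamma_*(z)$, holomorphic in $|z|<2^M$, with $\|\Gamma_*(z)\|_*\le K|\epsilon|$. At this fixed point $f=O(\epsilon)$, so
$$
b\,g_*=2\epsilon\log L+O(\epsilon^2).\tag{19}
$$
The Schwarz lemma gives the bound on $\Gamma_*^M-\Gamma_*^\infty$ in (iii).

**Uniqueness.** Let $\Gamma$ be a fixed point with $\|\Gamma\|_*<\varrho$, where $\varrho$ is small and independent of $\epsilon$. Lemma 10 gives $\|Z\|\le K\rho^3$ and $\|Y\|\le K\rho^2$, hence $\rho\le2|g|$.

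By Lemma 9(c), $[S_L^i\Sigma^\circ]_{\mathbf k}\to0$ for each $\mathbf k$. Iterating $\Sigma=S_L(\Sigma+\sigma)$ therefore shows that $\Sigma$ is given by (18).

If $g=0$, then $U=0$, so $\sigma=0$ and $\Gamma=0$. If $g\ne0$, then the equation in (16) holds with $|f|\le\frac14|b|$. So $\Gamma$ lies in the domain (15), if $a$ was chosen large enough, and it coincides with $\Gamma_*^M$.

**Stationarity.** For $L\le\ell\le L^3$, Theorem 1 and Lemma 9 show that $\mathcal R_\ell=\mathcal R^M_\ell$ is holomorphic near zero and that $\|\mathcal R_\ell\Gamma\|_*\le K\|\Gamma\|_*$. By Remark 8, $\mathcal R_\ell\mathcal R_{\ell'}=\mathcal R_{\ell\ell'}$ near zero whenever $\ell,\ell'\ge L$ and $\ell\ell'\le L^3$.

Let $\ell\in[L,L^2]$. Then $\mathcal R_\ell\Gamma_*^M$ is a fixed point of $\mathcal R_L$ of norm $O(\epsilon)$. It is not zero, since $\mathcal R_{L^3/\ell}$ maps it to $\Gamma_*^M$. By uniqueness it equals $\Gamma_*^M$. Thus $S_{e^{-t}}\Gamma_*^M$ solves (2) for $\log L\le t\le2\log L$, and by scale covariance for all $t$.

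**The exponent.** The derivative of the step at $\Gamma=0$ is triangular in the variables $(Z,Y,g,\Sigma^\circ,\mathsf m)$. Its diagonal blocks are, in this order:

- two operators of norm at most $\frac14$;
- the number $L^{2\epsilon}$;
- the operator $S_L$, which is power bounded by (11);
- the number $L^\alpha>4$.

For small $\epsilon$, its resolvent is therefore bounded, uniformly in $M$ and $z$, on the set $|\zeta|\ge2$, $|\zeta-L^\alpha|\ge1$.

By Cauchy's estimate, the derivative at $\Gamma_*(z)$ differs from the derivative at zero by $O(\epsilon)$ in operator norm. Analytic perturbation theory shows that its spectrum in $|\zeta|\ge2$ consists of one simple eigenvalue $\zeta(z)=L^\alpha+O(\epsilon)$, which is holomorphic in $z$. The Schwarz lemma gives the bound on $y_M-y_\infty$.

It remains to compute the first-order shift. At $\Gamma=0$, the right eigenvector is $\int\psi^2$, and the left eigenvector restricts to $\mathsf m(\cdot)$ on quadratic functionals. At $\Gamma_*(z)$, a variation of $\mathsf m$ changes $U'$ only by $O(\epsilon^2)$. By Appendix C,
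$$
\zeta(z)=L^\alpha\Big(1-\frac{N-2}{N-8}\,b\,g_*\Big)+O(\epsilon^2).
$$
Inserting (19) gives (ii). $\square$

## 5. Discussion and Outlook

The expansions of [11, 20] use Gram's inequality after a finite amount of covariance has been integrated. Lemma 6 acts on one monomial and one infinitesimal step. For this reason it survives a truncation, and it allows the coefficient of the Laplacian to depend on the field.

The two lines that leave a vertex in the 1PI loop can carry arbitrarily large momenta. A cell occupied by $m$ legs then costs up to $m^{2-2\beta/d}$, which is slightly more than $m$ when the quartic interaction is marginal. The weight $e^{-r|k|^{1/2}}$ with increasing $r$ supplies the extra damping.

The flow is continuous throughout, and the self-energy enters the propagator at every instant. The times $j\log L$ serve only to change coordinates. The rate $2^{-M}$ can be replaced by any geometric rate, at the price of smaller couplings, by using another ratio of the two values of $\eta$ in Section 4.1.

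Our results require weak coupling, and they concern truncations that keep the full momentum dependence of the retained vertices. We prove nothing about the derivative expansion or about bosonic fields. The most interesting next case is that of a Fermi surface, where the modes of Section 3 would have to be adapted to angular sectors.

## Appendix A. Proof of Lemma 4

Let $F=U_{m,\mathbf k}$. Choose a function in $C_c^\infty((-1,1)^d)$ that equals one on the support of $\varphi$. Let $\chi_k$ be the inverse Fourier transform of its translate by $k$. Then
$$
F(x)=\int F(y)\prod_i\chi_{k_i}(x_i-y_i)\,dy,\qquad
F(y)=\pi^{dm}\sum_{x\in(\pi\mathbb Z^d)^m}F(x)\prod_i\chi_{k_i}(y_i-x_i).
$$
The function $|\chi_k|$ is independent of $k$ and decays rapidly. Also $\omega(x)\le\omega(y)\prod_i(1+2|x_i-y_i|)^q$. Hence
$$
c^{-m}[U_m]_{\mathbf k}\le\sup_{x_1,a_1}\sum_{(x_i,a_i)_{i\ge2}}\omega(x)\,|F(x)|\le c^m[U_m]_{\mathbf k},\tag{A1}
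$$
where all $x_i$ are lattice points.

For $|A|=m-1$, the coefficient $X_{\nu,A}$ equals $\pm m!\,\pi^{dm/2}$ times the value of $U_{m,-\mathbf k}$ at the positions of $(\nu,A)$, where $\mathbf k$ lists their wave numbers. Each set $A$ corresponds to $(m-1)!$ ordered tuples. Tuples with a repeated mode contribute zero. So sums of $|X_{\nu,A}|$ over sets are equivalent, up to a factor $c^m$, to sums of the lattice values over tuples.

(a) By Lemma 5, $\sup_tW_t\le c^m\eta^{m-2}e^{-3\Theta_1(A)}$. We have $\Theta_2(\mathbf k)\le\Theta_1(A)$. By (7), the largest wave number in $A$ is at most $|k_\nu|+m+\Theta_1(A)^2$. Hence $\langle\mathbf k\rangle^\delta\le c^m\langle k_\nu\rangle^\delta e^{\Theta_1(A)}$.

The contribution of degree $m$ to $\|X\|_\eta$ is therefore at most
$$
c^m\eta^{m-2}|U_m|_{1,\delta}\,\sup_{k_\nu}\sum_{k_2,\dots,k_m}e^{-\Theta_1(k_2,\dots,k_m)},
$$
with the sum restricted by (7). Choose the position of the largest wave number, and sum freely over the others. The largest then has at most $(2m+1)^d$ possible values. So the sum is at most $c^m$, which proves (a).

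(b) Given $\mathbf k$, let $\nu$ be a leg with the largest wave number. Then $\langle k_\nu\rangle=\langle\mathbf k\rangle$ and $B(\nu,A)\le\Theta_2(\mathbf k)$. So $W_t\ge(\eta e^{-3})^{m-2}e^{-7\Theta_2(\mathbf k)}$. By (A1), $|U_m(t)|_{7,\delta}\le c^m\eta^{2-m}\|X\|_\eta$. Summing over $m$ proves (b). $\square$

## Appendix B. Proof of Lemma 9

Let $\Gamma_m^\ell$ have the vertex function $\hat\Gamma_m(p/\ell)$. In $\Gamma^\ell_{m,\mathbf k}$, insert $\sum_{k'}\varphi(p_i/\ell-k')^2=1$ for each leg. Only terms with $|k_i'-k_i/\ell|\le2$ occur, and there are at most $c^m$ of them.

Each term arises from $\Gamma_{m,\mathbf k'}$ by two operations. The first is a dilation, which does not increase the weighted $L^1$ norm. The second is multiplication of each leg by $\varphi(p/\ell-k')\varphi(p-k)$, which costs a constant per leg, uniformly in $\ell$. Thus
$$
[\Gamma_m^\ell]_{\mathbf k}\le c^m\max_{|k_i'-k_i/\ell|\le2}[\Gamma_m]_{\mathbf k'} .\tag{B1}
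$$
For these $\mathbf k'$ and $\ell\ge49$,
$$
7\Theta_2(\mathbf k')\le\Theta_2(\mathbf k)+14m,\qquad\langle\mathbf k'\rangle\le4\max(1,\langle\mathbf k\rangle/\ell).
$$
This proves (a). It also proves (b) and (c) in the region $\langle\mathbf k\rangle\ge\ell$.

Now let $\langle\mathbf k\rangle\le\ell$ and $m\le4$, and let $\hat\Gamma_m$ vanish to order $v\le2$ at zero. Only momenta $|p_i|\le1$ of $\hat\Gamma_m$ are involved. So we may replace $\Gamma_m$ by the kernel $F$ obtained by multiplying each leg by $\sum_{|k'|\le2}\varphi(p-k')^2$. The integral $\int\omega|F|$ is bounded by $c$ times the norm on the right side of (b) or (c). The moments of $F$ of order less than $v$ vanish.

In coordinates relative to the first leg,
$$
\Gamma^\ell_{m,\mathbf k}(x)=\int F(y)\,\Phi(x-y/\ell)\,dy,
$$
where $\Phi$ has the vertex function $\prod_i\varphi(p_i-k_i)$. A derivative of $\Phi$ of order $i\le2$ has weighted $L^1$ norm at most $c\langle\mathbf k\rangle^i$.

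Subtract from $\Phi(x-y/\ell)$ the terms of order less than $v$ in its Taylor expansion in $y$. The remainder has weighted $L^1$ norm at most $c\,(\langle\mathbf k\rangle/\ell)^v\omega(y)$. For $|y|\le\ell$ this is Taylor's formula. For $|y|\ge\ell$ it holds for each term separately, since $q\ge v$.

This proves (c). It also proves (b), because $\langle\mathbf k\rangle/\ell\le(\langle\mathbf k\rangle/\ell)^\delta$. $\square$

## Appendix C. The one-loop coefficients

At second order, the flow adds the increment of $\frac14\operatorname{Tr}(CH)^2$ between the initial and the final covariance. This expression equals $-\frac12\langle Q;Q\rangle$. Here $Q$ is the part of $\Gamma(\psi+\chi)$ that is quadratic in $\chi$, and the bracket is the connected Gaussian expectation. To extract the local part we take $\psi$ constant. A prime marks the second vertex.

**Model S.** Write $C=\Omega\,\mathsf c$ and $\mathsf a=\sum\psi_a\Omega_{ab}\chi_b$. The density of $Q$ is $g(2\psi^2\chi^2+4\mathsf a^2)+\mathsf m\chi^2$. Wick's rule gives
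$$
\langle\chi^2;\chi'^2\rangle=-2N\mathsf c^2,\qquad\langle\chi^2;\mathsf a'^2\rangle=2\psi^2\mathsf c^2,\qquad\langle\mathsf a^2;\mathsf a'^2\rangle=2(\psi^2)^2\mathsf c^2 .
$$
So $g$ changes by $-4(8-N)I_jg^2$ and $\mathsf m$ changes by $-4(2-N)I_j\,g\,\mathsf m$, where
$$
I_j=\int\frac{dp}{(2\pi)^d}\Big(|\hat{\mathsf c}^{(j)}_{\log L}(p)|^2-|\hat{\mathsf c}^{(j)}_0(p)|^2\Big).
$$
Thus $b_j=4(8-N)I_j$.

**Model GN.** Let $\mathsf c_\pm$ be the covariances of $\chi_\pm$. Put $\mathsf s=\psi_+\cdot\psi_-$, $\mathsf t=\chi_+\cdot\chi_-$ and $\mathsf a=\psi_+\cdot\chi_-+\chi_+\cdot\psi_-$. The density of $Q$ is $g(2\mathsf s\mathsf t+\mathsf a^2)$. Since $\psi_\pm\cdot\psi_\pm=0$,
$$
\langle\mathsf t;\mathsf t'\rangle=-N\mathsf c_+\mathsf c_-,\qquad\langle\mathsf t;\mathsf a'^2\rangle=2\mathsf s\,\mathsf c_+\mathsf c_-,\qquad\langle\mathsf a^2;\mathsf a'^2\rangle=0 .
$$
Moreover $\hat{\mathsf c}_+(p)\hat{\mathsf c}_-(-p)=|\hat{\mathsf c}_+(p)|^2$. Thus $b_j=-2(N-2)I_j$, with $\mathsf c=\mathsf c_+$ in the definition of $I_j$.

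In both models, $\hat{\mathsf c}^{(j)}_0(p)$ and the increment $\hat{\mathsf c}^{(j)}_{\log L}(p)-\hat{\mathsf c}^{(j)}_0(p)$ have the same phase. The increment is nonzero, independent of $j$, and exponentially decaying, and $\hat{\mathsf c}^{(j)}_0$ is uniformly bounded. Hence $K^{-1}\le I_j\le K$.
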